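\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pts}{\mathcal P}
\newcommand{\sphrs}{\mathcal S}
\newcommand{\exc}{\mathcal E}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}
\title{A Szemer\'edi--Trotter type theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
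We prove that $m$ points and $n$ bounded-degree varieties of any dimension, with $k$ degrees of freedom and pairwise finite complex intersections, determine $O(m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+m+n)$ incidences. There is no restriction on $m$ and $n$, no smoothness or transversality hypothesis, and no $\epsilon$ in the exponent. For real surfaces it is enough that the real intersections be finite; this proves a strong form of a conjecture of Zahl. The case of flats proves a conjecture of T\'oth. We also show that, for every $k$, the exponents are the best ones valid in all dimensions. The proof replaces polynomial partitioning by a system of unit vectors in isotropic position, which we analyze using polynomials that vanish to high order.
\end{abstract}
\maketitle

\section{Introduction}

The following theorem from \cite{SzT} answered a question of Erd\H{o}s.

\begin{thm}[Szemer\'edi--Trotter]
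Any $m$ points and $n$ lines in $\RR^2$ determine $O(m^{2/3}n^{2/3}+m+n)$ incidences, and this order of magnitude is attained.
\end{thm}

Pach and Sharir \cite{PS} extended the upper bound to plane curves that meet pairwise in boundedly many points, when boundedly many of the curves pass through any $k$ given points. Their bound is
\begin{equation}\label{eq:PS}
O\Big(m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+m+n\Big).
\end{equation}
This paper concerns the same bound for varieties of higher dimension. Throughout, $k\ge2$ and $C_0\geq 1$ are integers.

\begin{defn}
Let $\pts$ be a finite set of points and $\sphrs$ a finite family of sets, in $\RR^N$ or in $\CC^N$. A \emph{collection of incidences} is a set $I$ of pairs $(p,S)\in\pts\times\sphrs$ with $p\in S$.
\begin{itemize}
\item $I$ has \emph{$k$ degrees of freedom and multiplicity $C_0$} if, for any distinct $p_1,\dots,p_k\in\pts$, at most $C_0$ members $S$ of $\sphrs$ satisfy $(p_1,S),\dots,(p_k,S)\in I$.
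\item $I$ is \emph{isolated} if $p$ is an isolated point of $S\cap S'$ whenever $(p,S)$ and $(p,S')$ are different elements of $I$.
\end{itemize}
A family may contain the same set several times; the copies count as different members.
\end{defn}

If the members of $\sphrs$ have pairwise finite intersections, then every collection of incidences is isolated. The result that we improve is \cite[Theorem 1.3]{Zahl}.

\begin{thm}[Zahl]\label{thm:zahl}
Let $\pts\subset\RR^4$ consist of $m$ points. Let $\sphrs$ consist of $n$ smooth two-dimensional surfaces, each defined by a polynomial of degree at most $C_0$. Suppose that two of the surfaces share at most $C_0$ points, and that at most $C_0$ of them contain any $k$ given points. Let $I$ be a collection of incidences in which the surfaces incident to any one point have pairwise transverse tangent planes there. If $m\le n^{\frac{2k+2}{3k}}$, then $|I|$ is bounded by \eqref{eq:PS}.
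\end{thm}

Zahl conjectured that the restriction on $m$ and $n$ is unnecessary \cite[Conjecture 10.1]{Zahl}. He also pointed out that his method does not reach the next case, that of $3$-flats in $\RR^6$. Our first result removes the restriction, together with the smoothness and transversality hypotheses.

\begin{thm}[Point-surface incidences]\label{thm:surf}
Let $\pts\subset\RR^N$ consist of $m$ points. Let $\sphrs$ be a family of $n$ real algebraic sets of dimension at most two, each defined by polynomials of degree at most $C_0$. If $I$ is an isolated collection of incidences with $k$ degrees of freedom and multiplicity $C_0$, then
\[
|I|\le C\Big(m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+m+n\Big),
\]
where $C$ depends only on $N$, $k$ and $C_0$.
\end{thm}

Our main result allows arbitrary dimensions and degrees.

\begin{thm}[Point-variety incidences]\label{thm:main}
Let $\pts\subset\CC^N$ consist of $m$ points. Let $\sphrs$ be a family of $n$ irreducible varieties in $\CC^N$, and put $\Delta=\sum_{S\in\sphrs}\deg S$. If $I$ is an isolated collection of incidences with $k$ degrees of freedom and multiplicity $C_0$, then
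\begin{equation}\label{eq:main}
|I|\le C\Big(C_0^{\frac1{2k-1}}m^{\frac{k}{2k-1}}\Delta^{\frac{2k-2}{2k-1}}+C_0m+n\Big),
\end{equation}
where $C$ depends only on $N$ and $k$.
\end{thm}

In Section \ref{sec:real} we deduce the following corollary. Its case $k=2$ removes the $\epsilon$ from the theorem of Solymosi and Tao \cite{SoT}.

\begin{cor}[Transverse real varieties]\label{cor:trans}
Let $\pts\subset\RR^N$ consist of $m$ points, and let $\sphrs$ be a family of $n$ real algebraic sets of any dimensions, each defined by polynomials of degree at most $C_0$. Let $I$ have $k$ degrees of freedom and multiplicity $C_0$. Suppose that $S$ is a $C^1$ submanifold near $p$ for each $(p,S)\in I$, and that $T_pS\cap T_pS'=\{0\}$ for any two different elements $(p,S),(p,S')$ of $I$. Then $|I|$ is bounded by \eqref{eq:PS}, with a constant depending only on $N$, $k$ and $C_0$.
\end{cor}

Flats that share exactly one point are transverse there, so we obtain the bound conjectured by T\'oth \cite[Conjecture 3]{TothV1}.

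\begin{cor}[Flats]\label{cor:flats}
Given $m$ points and $n$ affine subspaces of $\RR^N$, no two of which share more than one point, the number of incidences is $O_N(m^{2/3}n^{2/3}+m+n)$. In particular, this bound holds for points and lines in the quaternionic plane.
\end{cor}

Distinct irreducible curves have finite intersection, so we also remove the $\epsilon$ from the bound of Sheffer, Szab\'o and Zahl \cite{SSZ}.

\begin{cor}[Complex curves]
Given $m$ points and $n$ distinct irreducible curves of degree at most $C_0$ in $\CC^N$, with at most $C_0$ of the curves through any $k$ of the points, the number of incidences is bounded by \eqref{eq:PS}, with a constant depending only on $N$, $k$ and $C_0$.
\end{cor}

For $k=2$, planar point-line configurations show that the bound \eqref{eq:PS} in these results is sharp up to the constant. For larger $k$, the exponents turn out to be sharp once the dimension is allowed to grow. Only the range $m^{1/2}<n<m^k$ is of interest, since outside it the linear terms of \eqref{eq:PS} dominate.

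\begin{thm}[Sharpness]\label{thm:sharp}
Let $k\ge2$, $\frac12<\beta<k$ and $\epsilon>0$. There are $N$ and $C_0$ such that the following exist for arbitrarily large $m$: a set of $m$ points in $\RR^N$, and $n$ smooth irreducible varieties in $\CC^N$, defined over $\RR$ and of degree at most $C_0$, such that
\begin{itemize}
\item any two of the varieties share at most $C_0$ points of $\CC^N$, and at most $C_0$ of them contain any $k$ given points of $\CC^N$;
\item $m^{\beta-\epsilon}\le n\le m^{\beta+\epsilon}$, and there are at least $m^{\frac{k}{2k-1}-\epsilon}n^{\frac{2k-2}{2k-1}}$ incidences.
\end{itemize}
\end{thm}

\begin{rem}
Two questions are not settled here. For real varieties of dimension three or more, we need either transversality or isolated \emph{complex} intersections. For $k\ge3$, we do not determine the best exponents in a fixed dimension. See Section \ref{sec:open}.
\end{rem}

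\subsection{Previous work}
T\'oth \cite{Toth} proved the Szemer\'edi--Trotter bound for lines in $\CC^2$. Solymosi and Tao \cite{SoT} treated transverse varieties of every dimension with two degrees of freedom, using the polynomial partitions of Guth and Katz \cite{GK}. Their main term is $m^{2/3+\epsilon}n^{2/3}$. Theorem \ref{thm:zahl} avoids this loss for surfaces by combining two levels of partitioning with the crossing lemma. Sheffer, Szab\'o and Zahl \cite{SSZ} dispensed with transversality for curves in $\CC^2$, again at the price of an $\epsilon$.

Walsh \cite{Wal20,Wal23} developed partitioning on varieties of high degree, and obtained bounds without an $\epsilon$ for real hypersurfaces and real curves. Tidor and Yu \cite{TY} did the same for semialgebraic graphs. The exponents for hypersurfaces and for semialgebraic graphs deteriorate with the ambient dimension, so these results do not give Corollary \ref{cor:flats}. Tidor, Yu and Zakharov \cite{TYZak} bound incidences with higher-dimensional flats in terms of their concentration on subvarieties, with polylogarithmic losses.

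Recently Lewko \cite{Lew} and Miao and Xie \cite{MX} found algebraic proofs of the planar Szemer\'edi--Trotter theorem that work over any field, with an extra term in positive characteristic. See also \cite{Yu}, and \cite{QH} for two-parameter families of plane curves. Our argument is different from theirs.

\subsection{Proof sketch}
Consider first lines in $\CC^2$ and a well-distributed set of points. Regard a point as the functional that evaluates polynomials of degree less than $E$. These functionals lie in a space of dimension about $E^2$, and those coming from one line span at most $E$ dimensions. After a linear change of variables, we can rescale them to unit vectors $y_p$ with $\sum_q|\langle y_p,y_q\rangle|^2=O(L)$ for each $p$, where $L=m/E^2$.

We think of $|\langle y_p,y_q\rangle|^2$ as the extent to which $p$ and $q$ lie in the same cell of a partition. In this ``soft'' partition a cell has $L$ points, and a line meets $(m/L)^{1/2}$ cells. By a trace inequality, a line with $r$ points contributes at least $r^2/E-r$ to $\sum_{p\ne q}|\langle y_p,y_q\rangle|^2$. Hence there are $O(mL+n(m/L)^{1/2})$ incidences, and optimizing $L$ gives the Szemer\'edi--Trotter bound.

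In general the points may cluster on subvarieties of high degree, and we must use different degrees $E$ at different points. The difficulty is to show that the vectors on a variety still span only $O((m/L)^{1/2})$ dimensions. To do this we give each incidence a weight $w(p,S)$ and prove two inequalities. First, the weights of any points of $S$ with linearly independent vectors add up to $O(\deg S)$. Second, for at least half of the points $p$, the product $w(p,S)w(p,S')$ is at least a constant times $L/m$ whenever $p$ is isolated in $S\cap S'$. At such a point, all varieties but one therefore have weight at least a constant times $(L/m)^{1/2}$, which is what we need.

\subsection{Major tools and techniques}
The normalization of the vectors is a version of the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. Scaling followed by a trace inequality was used for Sylvester--Gallai problems in \cite{BDWY,DSW1}, and isotropic position was used to cluster points in \cite{DSW2}.

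The weights are built from polynomials whose orders of vanishing at different points are shifted by ``handicaps''. This idea, and that of choosing the handicaps to balance the points, come from the work on joints of Yu and Zhao \cite{YZ} and of Tidor, Yu and Zhao \cite{TYZ}. The factors of our weights play a role like that of Walsh's partial degrees \cite{Wal20}. Lemma \ref{lem:secant} is related to a theorem of Sather-Wagstaff on symbolic powers \cite{SW}, and Lemma \ref{lem:bezout} is in the spirit of Demailly's self-intersection inequality \cite{Dem}. Lifting to jets in order to handle tangencies appears in \cite{ESZ}. We prove the versions of these tools that we use.

\subsection{Notation}
A variety is a Zariski closed subset of $\CC^N$. We write $\ord_pf$ for the order of vanishing of a polynomial $f$ at $p$, and $\partial_v$ for the derivative in the direction $v$. The multiplicity $\mult_pY$ of an irreducible variety is a positive integer, at most $\deg Y$, if $p\in Y$, and is zero otherwise. Subscripts in $O(\cdot)$ list the parameters on which the constant may depend.

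\section{Preliminaries: multiplicities, interpolation and isotropic position}

\subsection{B\'ezout's theorem}
We use the following standard form of B\'ezout's theorem. See \cite[\S8.4 and Corollary 12.4]{Fulton}; the corollary is applied after cutting by a generic affine subspace of codimension $\dim Y-1$ through $p$.

\begin{prop}\label{prop:bezout}
Let $Y$ be an irreducible variety of positive dimension, and let $F$ be a polynomial that does not vanish identically on $Y$. Let $\sum_ia_iY_i$ be the divisor of $F$ on $Y$, so that the $a_i$ are positive integers and the $Y_i$ are irreducible of dimension $\dim Y-1$. Then
\[
\sum_ia_i\deg Y_i\le\deg F\,\deg Y,\qquad \sum_ia_i\mult_pY_i\ge\ord_pF\,\mult_pY\quad\text{for all }p\in Y.
\]
\end{prop}

At a smooth point $p$ of $Y$, the function $F|_Y$ vanishes to order $\sum_i a_i\mult_pY_i$, and this is at most $\deg F\deg Y$.

\subsection{Interpolation}
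For a finite set $A\subset\CC^N$ and $j\ge0$, let $\rho_j(A)$ be the dimension of the space of functions on $A$ given by polynomials of degree less than $2^j$. This is the rank of a set of evaluation functionals, so $\rho_j$ is submodular. We call $A$ \emph{$j$-independent} if $\rho_j(A)=|A|$.

\begin{lem}\label{lem:interp}
\begin{enumerate}
\item[(a)] If $A\subset B$, then $\rho_j(B)-\rho_j(A)\le\rho_{j+1}(B)-\rho_{j+1}(A)$.
\item[(b)] The union of two disjoint $j$-independent sets is $(j+1)$-independent.
\item[(c)] Let $s\ge1$ be an integer. Among polynomials of degree less than $s2^j$, those that vanish to order at least $s$ at every point of $A$ have codimension at most $s^N\rho_j(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The left side is the dimension of the space of restrictions to $B$ of the polynomials of degree less than $2^j$ that vanish on $A$. This space grows with $j$.

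(b) Call the sets $A$ and $B$, and let $p\in A$. Choose $\ell$ of degree less than $2^j$ that equals $1$ at $p$ and $0$ on the rest of $A$. Choose an affine function $a$ that vanishes at $p$ and nowhere on $B$, and $h$ of degree less than $2^j$ that equals $1/a$ on $B$. Then $\ell(1-ah)$ has degree less than $2^{j+1}$, equals $1$ at $p$, and vanishes on the rest of $A\cup B$. The same argument applies to $p\in B$.

(c) Fix a monomial order that refines the degree. Let $\Sigma$ be the set of exponents of degree less than $2^j$ that are not leading exponents of polynomials vanishing on $A$. Then $|\Sigma|=\rho_j(A)$. Given an exponent $\gamma$ with $|\gamma|<s2^j$, put $\gamma'=\lfloor\gamma/s\rfloor$ coordinatewise, so that $|\gamma'|<2^j$. If $\gamma'\notin\Sigma$, take $g$ vanishing on $A$ with leading exponent $\gamma'$. Then $x^{\gamma-s\gamma'}g^s$ has leading exponent $\gamma$ and vanishes to order at least $s$ on $A$. At most $s^N|\Sigma|$ exponents $\gamma$ are not obtained in this way.
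\end{proof}

\subsection{Isotropic position}

\begin{lem}\label{lem:forster}
Let $(\xi_p)_{p\in\pts}$ be vectors in a finite-dimensional Hermitian space, and suppose that $|A|\le L\dim\spn\{\xi_p:p\in A\}$ for every $A\subset\pts$. Then there are an invertible linear map $\Gamma$ and numbers $c_p>0$ such that the $y_p=c_p\Gamma\xi_p$ are unit vectors and
\[
\sum_{q\in\pts}|\langle y_p,y_q\rangle|^2\le2L\qquad\text{for all }p\in\pts.
\]
\end{lem}

\begin{proof}
For $u\in\RR^\pts$ define
\[
M(u)=\Id+\sum_pe^{u_p}\xi_p\xi_p^*,\qquad\Theta(u)=2L\log\det M(u)-\sum_pu_p.
\]
Go through the points with $u_p>0$ in decreasing order of $u_p$, keeping a point if its vector is independent of the vectors already kept. Let $B$ be the resulting set. For each $s\ge0$, the hypothesis shows that $B$ contains at least a $1/L$ fraction of the points with $u_p>s$. Integrating over $s$ gives $L\sum_{p\in B}u_p\ge\sum_{p\in\pts}\max(u_p,0)$.

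By the Cauchy--Binet formula, $\det M(u)$ is at least $\exp(\sum_{p\in B}u_p)$ times the Gram determinant of $(\xi_p)_{p\in B}$. There are finitely many possible $B$, and each has positive Gram determinant. Hence $\Theta(u)\ge\sum_p|u_p|-C$ with $C$ independent of $u$, and $\Theta$ attains its minimum.

At a minimum, put $M=M(u)$. Differentiating gives $2Le^{u_p}\xi_p^*M^{-1}\xi_p=1$ for every $p$. Thus $y_p=(2Le^{u_p})^{1/2}M^{-1/2}\xi_p$ is a unit vector, and $\sum_qy_qy_q^*=2L(\Id-M^{-1})\le2L\Id$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} step 1: soft partitions}\label{sec:soft}

The following theorem is our substitute for a polynomial partition. It does not depend on a choice of family $\sphrs$.

\begin{thm}[Soft partitions]\label{thm:part}
Let $\pts\subset\CC^N$ consist of $m$ points, and let $L\ge2$ be real. For each $p\in\pts$ there are a unit vector $y_p$, in a common Hermitian space, and a set $\exc_p$ of irreducible varieties through $p$, with the following properties.
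\begin{enumerate}
\item[(i)] $\sum_{q\in\pts}|\langle y_p,y_q\rangle|^2\le2L$ for every $p\in\pts$.
\item[(ii)] For every irreducible variety $S$, the vectors $y_p$ with $p\in\pts\cap S$ and $S\notin\exc_p$ span a space of dimension at most $1+O_N\big((m/L)^{1/2}\deg S\big)$.
\item[(iii)] If $S,S'\in\exc_p$, then $p$ is not an isolated point of $S\cap S'$.
\end{enumerate}
\end{thm}

\subsection{Initial reductions}
We may assume that $N\ge2$. It suffices to prove the following statement.

\begin{prop}\label{prop:half}
If $m\ge L\ge2$, there is a subset $\pts'\subset\pts$ with $|\pts'|\ge m/2$ for which the conclusions of Theorem \ref{thm:part} hold, with the bound $O_N((m/L)^{1/2}\deg S)$ in \textup{(ii)}.
\end{prop}

Indeed, apply the proposition to $\pts$, then to $\pts\setminus\pts'$, and so on, until fewer than $L$ points remain. Give all the remaining points the same unit vector and put $\exc_p=\emptyset$ for them. Place the vectors from different rounds in mutually orthogonal spaces. Properties (i) and (iii) are preserved, and the bounds in (ii) form a geometric series.

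From here until the end of Section \ref{sec:span} we assume that $m\ge L\ge2$ and $N\geq 2$.

\subsection{Assigning a degree to each point}

\begin{lem}\label{lem:classes}
There are sets $\pts=Q_0\supset Q_1\supset\cdots$, with $Q_j=\emptyset$ when $2^j\ge m$, such that the sets $\pts_j=Q_j\setminus Q_{j+1}$ satisfy
\begin{gather}
|A|\le L\big(\rho_{j+1}(Q_{j+1}\cup A)-\rho_{j+1}(Q_{j+1})\big)\quad\text{for all }A\subset\pts_j,\label{eq:sparse}\\
\sum_j\rho_j(\pts_j)\le3m/L.\label{eq:total}
\end{gather}
\end{lem}

\begin{proof}
Among the sets $Q\subset\pts$ that maximize $|Q|-L\rho_j(Q)$, let $Q_j$ be one of largest size. Since $\rho_0(Q)=1$ for nonempty $Q$ and $m\ge L$, we have $Q_0=\pts$. If $2^j\ge m$, every subset of $\pts$ is $j$-independent, so $Q_j=\emptyset$.

For $A\subset Q_{j+1}$, Lemma \ref{lem:interp}(a) and the choice of $Q_{j+1}$ give
\begin{equation}\label{eq:remove}
\rho_j(Q_{j+1})-\rho_j(Q_{j+1}\setminus A)\le\rho_{j+1}(Q_{j+1})-\rho_{j+1}(Q_{j+1}\setminus A)\le|A|/L.
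\end{equation}
Take $A=Q_{j+1}\setminus Q_j$. By submodularity and \eqref{eq:remove}, $\rho_j(Q_j\cup A)-\rho_j(Q_j)\le|A|/L$. So $Q_j\cup A$ is also a maximizer at level $j$, which forces $A=\emptyset$. Thus the sets are nested. Inequality \eqref{eq:sparse} follows by comparing the maximizer $Q_{j+1}$ with $Q_{j+1}\cup A$.

Let $B_1$ be a maximal $j$-independent subset of $Q_{j+1}$, and let $B_2$ be a maximal $j$-independent subset of $Q_{j+1}\setminus B_1$. By \eqref{eq:remove} with $A=B_1$, we have $|B_2|\ge|B_1|/2$. Lemma \ref{lem:interp}(b) now gives $\rho_{j+1}(Q_{j+1})\ge\frac32\rho_j(Q_{j+1})$. Comparing the maximizer $Q_j$ with $Q_{j+1}$, we get
\[
\rho_j(Q_j)\le\rho_j(Q_{j+1})+|\pts_j|/L\le\tfrac23\rho_{j+1}(Q_{j+1})+|\pts_j|/L.
\]
Summing over $j$ yields $\sum_j\rho_j(Q_j)\le3m/L$, which implies \eqref{eq:total}.
\end{proof}

\subsection{The vectors}
Let $U_j$ be the space of polynomials of degree less than $2^{j+1}$ that vanish on $Q_{j+1}$. For $p\in\pts_j$, let $\xi_p\in U_j^*$ be evaluation at $p$. We regard all these functionals as vectors in the direct sum of the $U_j^*$ with $\pts_j\neq\emptyset$, equipped with any Hermitian inner product.

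For $A\subset\pts_j$, the difference of ranks in \eqref{eq:sparse} is the dimension of $\spn\{\xi_p:p\in A\}$. Summing over $j$ verifies the hypothesis of Lemma \ref{lem:forster}. Let $(y_p)_{p\in\pts}$ be the resulting unit vectors. They satisfy property (i), and they have the same independent subsets as the $\xi_p$. This gives the following fact.

\begin{lem}\label{lem:separate}
Suppose that $(y_p)_{p\in B}$ are linearly independent, and let $p_0\in B\cap\pts_j$. Then some polynomial of degree less than $2^{j+1}$ equals $1$ at $p_0$ and vanishes at all other points of $B\cap Q_j$.
\end{lem}

\begin{proof}
The functionals $\xi_p$, $p\in B\cap\pts_j$, are independent on $U_j$. So some element of $U_j$ equals $1$ at $p_0$ and vanishes on the rest of $B\cap\pts_j$. It also vanishes on $Q_{j+1}$.
\end{proof}

\section{Interlude: polynomials vanishing to high order}

Fix a power of two $D\ge m$. Let $W$ be the space of polynomials of degree at most $D$, so that $\dim W\ge D^N/N!$. For $p\in\pts_j$ put
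\[
t_p=D/2^j,
\]
which is an integer between $1$ and $D$.

\subsection{Handicaps}
Given $\alpha\in\ZZ^\pts$ and $\lambda\in\ZZ$, let
\[
W^\lambda=\{f\in W:\ord_pf\ge\lambda+\alpha_p\text{ for all }p\in\pts\}.
\]
These spaces decrease with $\lambda$. They equal $W$ for $\lambda\le-\max_p\alpha_p$, and they are zero for $\lambda>D-\max_p\alpha_p$. Moreover
\begin{equation}\label{eq:deriv}
\partial_vW^\lambda\subset W^{\lambda-1}\qquad\text{for all }v\in\CC^N.
\end{equation}
For $u\ge0$, the elements of $W^{u-\alpha_p}$ vanish to order at least $u$ at $p$. Let $G_{p,u}$ be the space of their homogeneous Taylor components of degree $u$ at $p$, and put $G_p=\bigoplus_{u\geq 0}G_{p,u}$. By \eqref{eq:deriv}, $G_p$ is closed under differentiation.

\begin{lem}\label{lem:handicap}
We can choose $\alpha$ so that $\dim G_p\ge(\dim W)/m$ for every $p\in\pts$.
\end{lem}

\begin{proof}
Define
\[
\Psi(\alpha)=\sum_{\lambda\in\ZZ}\lambda\dim(W^\lambda/W^{\lambda+1})+\frac{\dim W}{m}\sum_{p\in\pts}\alpha_p.
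\]
The first sum is at most $(D-\max_p\alpha_p)\dim W$, so $\Psi\le D\dim W$. Since $m\Psi$ is an integer, $\Psi$ attains a maximum. Let $\alpha$ be a maximizer.

The first sum equals $\lambda_0\dim W+\sum_{\lambda>\lambda_0}\dim W^\lambda$ for every sufficiently negative $\lambda_0$. Increase one coordinate $\alpha_p$ by $1$. If $\lambda+\alpha_p\ge0$, this replaces $W^\lambda$ by the kernel of the surjection $W^\lambda\to G_{p,\lambda+\alpha_p}$; otherwise $W^\lambda$ is unchanged. So $\Psi$ changes by $(\dim W)/m-\dim G_p$, and this cannot be positive.
\end{proof}

We fix such an $\alpha$ from now on.

\subsection{Forms of low degree}
Although $G_p$ is large, it usually contains few forms of degree comparable to $t_p$ or smaller. Put $g_p=\sum_{u<Nt_p}\dim G_{p,u}$.

\begin{lem}\label{lem:thin}
The set $\pts'=\{p\in\pts:g_p\le6N^Nt_p^N/L\}$ contains at least $m/2$ points.
\end{lem}

\begin{proof}
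Fix $j$ with $\pts_j\ne\emptyset$, and write $t=D/2^j$. For each $p\in\pts_j$ choose a polynomial $\chi_p$ of degree less than $m$ that equals $1$ at $p$ and vanishes on the rest of $\pts$. For each $u<Nt$ choose elements $f\in W^{u-\alpha_p}$ whose components of degree $u$ at $p$ form a basis of $G_{p,u}$. Give the products $\chi_pf$ the label $(p,u)$. In total we have $\sum_{p\in\pts_j}g_p$ products, each of degree less than $2D\le Nt\,2^j$.

Consider a nontrivial linear combination of them. Among the labels that occur, choose $(p,u)$ with $u-\alpha_p$ minimal. A product with label $(p',u')$, $p'\ne p$, vanishes at $p$ to order at least $1+u'-\alpha_{p'}+\alpha_p>u$. A product with label $(p,u')$, $u'>u$, also vanishes there to order greater than $u$. The remaining products have independent components of degree $u$. Hence the combination has order exactly $u<Nt$ at $p$.

The products are therefore independent modulo the polynomials that vanish to order $Nt$ on $\pts_j$. By Lemma \ref{lem:interp}(c), $\sum_{p\in\pts_j}g_p\le(Nt)^N\rho_j(\pts_j)$. Together with \eqref{eq:total} this gives $\sum_{p\in\pts}g_p/t_p^N\le3N^Nm/L$, and the lemma follows from Markov's inequality.
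\end{proof}

\subsection{Secant directions}
For an irreducible variety $Y$, let $T(Y)$ be the largest $\lambda$ such that some element of $W^\lambda$ does not vanish identically on $Y$. For $p\in\pts\cap Y$ put
\[
\tau_p(Y)=T(Y)+\alpha_p.
\]
Then $\tau_p(Y)\le D$ and $\tau_p(\{p\})\le0$. We record two properties.
\begin{enumerate}
\item[(T1)] Some $f\in W$ that does not vanish identically on $Y$ satisfies $\ord_pf\ge\tau_p(Y)$ for all $p\in\pts\cap Y$.
\item[(T2)] Every $f\in W^\lambda$ vanishes to order at least $\lambda-T(Y)$ at every point of $Y$.
\end{enumerate}
The first is the definition of $T(Y)$. The second holds because, by \eqref{eq:deriv}, the derivatives of $f$ of order less than $\lambda-T(Y)$ lie in $W^{T(Y)+1}$.

\begin{lem}\label{lem:secant}
Let $Y,Y'$ be irreducible varieties, and let $p\in\pts$ be an isolated point of $Y\cap Y'$. Let $s\ge0$ be an integer with $\tau_p(Y)\le s$ and $\tau_p(Y')\le s$. Then the vectors $v$ with $\partial_v^{2s+1}G_p=0$ span a space of dimension at least $\dim Y+\dim Y'$.
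\end{lem}

\begin{proof}
Let $V$ be their span, and suppose that $\dim V<\dim Y+\dim Y'$. Choose a linear map $\pi\colon\CC^N\to\CC^{\dim V}$ that is injective on $V$. The variety
\[
\{(x,x')\in Y\times Y':\pi(x)=\pi(x')\}
\]
has positive dimension at $(p,p)$. It therefore contains a sequence $(x_i,x_i')\ne(p,p)$ converging to $(p,p)$. Since $p$ is isolated in $Y\cap Y'$, the distance $\delta_i=|x_i-x_i'|$ is nonzero for large $i$. Pass to a subsequence along which $v_i=(x_i-x_i')/\delta_i$ converges to a unit vector $v$. Then $\pi(v)=0$, so $v\notin V$. We obtain a contradiction by showing that $\partial_v^{2s+1}G_p=0$.

Let $\Phi\in G_{p,2s+1}$ be the component of $f\in W^{2s+1-\alpha_p}$. By (T2), $f$ vanishes to order at least $s+1$ at each point of $Y\cup Y'$. So the one-variable polynomial $f(x_i'+zv_i)$ is divisible by $z^{s+1}(z-\delta_i)^{s+1}$. Letting $i\to\infty$, we see that $f(p+zv)$ is divisible by $z^{2s+2}$. Its coefficient of $z^{2s+1}$ is $\Phi(v)$. Thus $\Phi(v)=0$, or equivalently $\partial_v^{2s+1}\Phi=0$.

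Now let $\Phi\in G_{p,u}$ with $u>2s+1$. Its partial derivatives of order $u-2s-1$ lie in $G_{p,2s+1}$, so $\partial_v^{2s+1}$ annihilates them. Hence $\partial_v^{2s+1}\Phi$ is a form of degree $u-2s-1$ all of whose partial derivatives of that order vanish, and it is zero. Forms of degree at most $2s$ are annihilated trivially.
\end{proof}

\section{Proof of Theorem \ref{thm:main} step 2: the span of a variety}\label{sec:span}

Let $S$ be an irreducible variety of dimension $d$, and let $p\in\pts\cap S$. For $1\le e\le d$ define
\[
s_e(p,S)=\max\Big(t_p,\ \min_Y\tau_p(Y)\Big),
\]
where $Y$ runs over the irreducible $e$-dimensional varieties with $p\in Y\subset S$. This is an integer between $t_p$ and $D$. The \emph{weight} of $(p,S)$ is
\[
w(p,S)=\prod_{e=1}^d\frac{s_e(p,S)}{D}.
\]

\subsection{Two varieties through one point}

\begin{lem}\label{lem:local}
There is $c>0$, depending only on $N$, with the following property. If $S,S'$ are irreducible and $p\in\pts'$ is an isolated point of $S\cap S'$, then $w(p,S)w(p,S')\ge cL/m$.
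\end{lem}

\begin{proof}
Let $d=\dim S$ and $d'=\dim S'$. Since the intersection has an isolated point, $d+d'\le N$. List the $d$ numbers $s_e(p,S)$, the $d'$ numbers $s_e(p,S')$, and $N-d-d'$ copies of $D$ as $r_1\le\dots\le r_N$. Then
\[
r_1\cdots r_N=D^Nw(p,S)w(p,S').
\]

We claim that for each $i$, the vectors $v$ with $\partial_v^{2r_i+1}G_p=0$ span at least $i$ dimensions. If $r_i=D$, every vector has this property. Otherwise $r_1,\dots,r_i$ all come from $S$ and $S'$. Let $e$ and $e'$ be the largest indices contributed by $S$ and by $S'$, taking $0$ if there are none. Then $e+e'\ge i$. There are irreducible varieties $Y\subset S$ and $Y'\subset S'$ through $p$, of dimensions $e$ and $e'$, with $\tau_p(Y),\tau_p(Y')\le r_i$; in dimension zero we use $\{p\}$. The claim now follows from Lemma \ref{lem:secant}.

We can therefore choose, one vector at a time, a basis $v_1,\dots,v_N$ of $\CC^N$ with $\partial_{v_i}^{2r_i+1}G_p=0$ for each $i$. Use the corresponding coordinates, and let $\Sigma$ be the set of lexicographic leading exponents of the nonzero homogeneous elements of $G_p$. It has exactly $\dim G_{p,u}$ elements of degree $u$, and it lies in $\prod_i[0,2r_i]$.

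The set $\Sigma$ is closed under decreasing a positive coordinate by one. Indeed, if $\Phi$ has leading exponent $\gamma$ and $\gamma_i>0$, then the leading exponent of $\partial_{v_i}\Phi\in G_p$ is $\gamma$ with $\gamma_i$ decreased by one. Write $t=t_p$, and tile the positive orthant by translates of $[0,t)^N$. By the closure property, each tile contains at most $|\Sigma\cap[0,t)^N|\le g_p$ elements of $\Sigma$. Since $r_i\ge t$, at most $\prod_i(3r_i/t)$ tiles meet $\Sigma$. Lemmas \ref{lem:handicap} and \ref{lem:thin} now give
\[
\frac{D^N}{N!\,m}\le\dim G_p=|\Sigma|\le\frac{3^Ng_p}{t^N}\,r_1\cdots r_N\le\frac{6(3N)^N}{L}\,D^Nw(p,S)w(p,S').\qedhere
\]
\end{proof}

\subsection{Many points on one variety}

\begin{lem}\label{lem:bezout}
Let $S$ be an irreducible variety of dimension $d$. If $B\subset\pts\cap S$ and the vectors $(y_p)_{p\in B}$ are linearly independent, then $\sum_{p\in B}w(p,S)\le3^d\deg S$.
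\end{lem}

\begin{proof}
We show by induction on $e$ that every irreducible $e$-dimensional variety $Y\subset S$ satisfies
\begin{equation}\label{eq:induct}
\sum_{p\in B}\mult_pY\prod_{i=1}^es_i(p,S)\le(3D)^e\deg Y.
\end{equation}
The lemma follows on taking $Y=S$. The case $e=0$ is trivial, so let $e\ge1$. We may assume that $Y$ meets $B$.

Let $j$ be the least index such that $B\cap Y\cap\pts_j$ contains a point $p_0$. Then $B\cap Y\subset Q_j$, and $t_p\le D/2^j$ for all $p\in B\cap Y$. Let $\ell$ be the polynomial that Lemma \ref{lem:separate} gives for $p_0$. Let $a$ be an affine function that vanishes at $p_0$ but not identically on $Y$, and let $f$ be given by (T1). Put
\[
F=f\cdot(a\ell)^{D/2^j}.
\]
Then $\deg F\le3D$. None of $f,a,\ell$ vanishes identically on the irreducible variety $Y$, so neither does $F$. The product $a\ell$ vanishes on $B\cap Y$, and hence
\[
\ord_pF\ge\max(\tau_p(Y),t_p)\ge s_e(p,S)\qquad\text{for all }p\in B\cap Y.
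\]
Let $\sum_la_lY_l$ be the divisor of $F$ on $Y$. By Proposition \ref{prop:bezout} and the induction hypothesis, the left side of \eqref{eq:induct} is at most
\[
\sum_la_l\sum_{p\in B}\mult_pY_l\prod_{i=1}^{e-1}s_i(p,S)\le(3D)^{e-1}\sum_la_l\deg Y_l\le(3D)^e\deg Y.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
Take $\pts'$ from Lemma \ref{lem:thin} and the vectors $y_p$ from Section \ref{sec:soft}. Property (i) has already been checked. For $p\in\pts'$, let $\exc_p$ consist of the irreducible varieties $S\ni p$ with $w(p,S)<(cL/m)^{1/2}$. Property (iii) follows from Lemma \ref{lem:local}. For (ii), choose a basis $(y_p)_{p\in B}$ from among the vectors in question. Each $p\in B$ has $w(p,S)\ge(cL/m)^{1/2}$, so Lemma \ref{lem:bezout} gives $|B|\le3^Nc^{-1/2}(m/L)^{1/2}\deg S$.
\end{proof}

This completes the proof of Theorem \ref{thm:part}.

\section{Proof of Theorem \ref{thm:main} step 3: counting incidences}

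We prove a statement that makes no assumption about how the varieties intersect. This form will be needed for real surfaces.

\begin{prop}\label{prop:count}
Let $\pts$, $\sphrs$ and $\Delta$ be as in Theorem \ref{thm:main}, and let $I$ be any collection of incidences with $k$ degrees of freedom and multiplicity $C_0$. There is a subset $I^*\subset I$ such that $|I\setminus I^*|$ obeys the bound \eqref{eq:main}, and $p$ is not an isolated point of $S\cap S'$ whenever $(p,S),(p,S')\in I^*$.
\end{prop}

If $I$ is isolated, then $I^*$ contains at most one incidence for each point. So Theorem \ref{thm:main} follows at once.

\begin{proof}
We may assume that $m,n\geq 1$. Apply Theorem \ref{thm:part} with a parameter $L\geq 2$ to be chosen, and let $I^*=\{(p,S)\in I:S\in\exc_p\}$. By (iii), $I^*$ has the required intersection property. Write
\[
\omega(p,q)=|\langle y_p,y_q\rangle|^2\in[0,1],\qquad\pts_S=\{p:(p,S)\in I\setminus I^*\}.
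\]
Call $(p,S)\in I\setminus I^*$ \emph{heavy} if $\sum_{q\in\pts_S}\omega(p,q)\ge k$, and \emph{light} otherwise.

Suppose that $(p,S)$ is heavy. After removing up to $k-1$ points from $\pts_S$, the sum of $\omega(p,q)$ over the remaining points is still at least $1$. It follows that
\[
\sum\omega(p,q_1)\cdots\omega(p,q_{k-1})\ge1,
\]
where the sum is over ordered tuples of distinct points of $\pts_S\setminus\{p\}$. Fix $p$ and add these inequalities over $S$. Each tuple occurs at most $C_0$ times. By (i), there are at most $C_0(2L)^{k-1}$ heavy incidences at $p$.

Now fix $S$, and suppose that it has $r\geq 1$ light incidences. Let $A$ be the Gram matrix of the corresponding vectors $y_p$. It has trace $r$, and $\operatorname{tr}(A^2)\le kr$. Applying the Cauchy--Schwarz inequality to its nonzero eigenvalues gives $r^2\le\operatorname{rank}(A)\operatorname{tr}(A^2)$. Thus $r\le k\operatorname{rank}(A)$, and the rank is bounded by (ii). Altogether
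\[
|I\setminus I^*|=O_{N,k}\big(C_0mL^{k-1}+\Delta(m/L)^{1/2}+n\big).
\]
Take $L=\max(2,L_0)$, where $L_0=(\Delta/(C_0m^{1/2}))^{2/(2k-1)}$. Since
\[
C_0mL_0^{k-1}=\Delta(m/L_0)^{1/2}=C_0^{\frac1{2k-1}}m^{\frac k{2k-1}}\Delta^{\frac{2k-2}{2k-1}},
\]
this gives \eqref{eq:main}.
\end{proof}

\section{Real varieties}\label{sec:real}

In this section, implicit constants depend only on $N$, $k$ and $C_0$. We use three standard facts, for which see \cite[\S4]{SoT}. A variety defined by polynomials of bounded degree has boundedly many irreducible components, each of bounded degree. An irreducible variety of degree $\delta$ is the common zero set of polynomials of degree at most $\delta$. Its singular points are covered by boundedly many subvarieties of smaller dimension and of degree bounded in terms of $\delta$ and $N$.

\subsection{Passing to smooth points}

\begin{lem}\label{lem:strat}
Let $S\subset\RR^N$ be defined by polynomials of degree at most $C_0$. There are $O(1)$ irreducible varieties $X$, defined over $\RR$ and of degree $O(1)$, such that $X\cap\RR^N\subset S$ and $\dim X\le\dim_\RR S$ for each of them, and every point of $S$ is a smooth point of one of them.
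\end{lem}

\begin{proof}
Begin with the irreducible components of the complex zero set of the defining polynomials, and process each variety $X$ as follows. If $X$ differs from its conjugate $\overline X$, its real points lie in $X\cap\overline X$. In that case discard $X$ and process the components of $X\cap\overline X$. If $X=\overline X$, keep $X$ provided that it has a smooth real point, and then process irreducible subvarieties covering its singular locus. The dimension drops at each step, so the process produces $O(1)$ varieties of degree $O(1)$. Near a smooth real point, $X\cap\RR^N$ is a manifold of real dimension $\dim X$. Hence $\dim X\le\dim_\RR S$ for each variety that is kept.
\end{proof}

Let $\pts,\sphrs,I$ be as in Theorem \ref{thm:surf} or Corollary \ref{cor:trans}. Replace each $S$ by its varieties $X$. Replace each $(p,S)\in I$ by a single pair $(p,X)$ in which $p$ is a smooth point of $X$. We obtain a family of $O(n)$ irreducible varieties of degree at most some $\delta=O(1)$, and a collection $\tilde I$ of incidences with $|\tilde I|=|I|$. Two members incident to the same point come from different members of $\sphrs$. In particular, $\tilde I$ has $k$ degrees of freedom and multiplicity $C_0$.

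\begin{proof}[Proof of Corollary \ref{cor:trans}]
If $(p,X)\in\tilde I$ comes from $(p,S)$, then $T_pX$ is the complexification of a subspace of $T_pS$. Hence $T_pX\cap T_pX'=\{0\}$ for different members $X,X'$ incident to $p$. Both are smooth at $p$, so $p$ is isolated in $X\cap X'$. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Surfaces}
The following observation is where we use that the dimension is two.

\begin{lem}\label{lem:plane}
Let $G$ be a holomorphic map from a neighborhood of $z_0\in\RR^2$ in $\CC^2$ to $\CC^l$, taking real values at real points. Suppose that $z_0$ is isolated among the real zeros of $G$, but not among its complex zeros. Then $dG(z_0)=0$.
\end{lem}

\begin{proof}
Otherwise some coordinate of $G$ has nonzero differential at $z_0$. Near $z_0$, the zero set of that coordinate is a smooth curve, with a holomorphic parametrization $\gamma$ that is real on the real axis and has $\gamma(0)=z_0$. The zeros of $G\circ\gamma$ accumulate at $0$, so $G\circ\gamma$ vanishes identically. This gives an arc of real zeros of $G$ through $z_0$, a contradiction.
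\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surf}]
If $(p,X)$ and $(p,X')$ are different elements of $\tilde I$, then $p$ is isolated in $X\cap X'\cap\RR^N$. When these varieties have positive dimension, it follows that $X\ne X'$ as sets. We treat the members of each dimension separately. Those of dimension zero contribute $O(n)$ incidences. The incidences with members of dimension one form an isolated collection, so Theorem \ref{thm:main} applies to them. Let $I_0$ be the set of incidences with members of dimension two, and discard the surfaces that do not occur in $I_0$.

Make a generic real linear change of coordinates. Then, for each $(p,X)\in I_0$, the surface $X$ is near $p$ the graph of a holomorphic map $\phi_{p,X}$ of $(x_1,x_2)$, which is real at real points. Write $\bar p$ for the first two coordinates of $p$, and $J^i\phi$ for the list of partial derivatives of $\phi$ of orders $0,\dots,i$.

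Let $X^\circ\subset X$ be the Zariski open set of smooth points at which the projection to $(x_1,x_2)$ is locally biholomorphic. The derivatives in $J^i\phi$ define holomorphic functions on $X^\circ$. These are given by rational functions of degree $O_i(1)$, as one sees by implicitly differentiating the irreducible relation on $X$ between $x_1$, $x_2$ and each other coordinate; that relation has degree at most $\delta$. Let $X^{(i)}$ be the closure of the image of $X^\circ$ under $x\mapsto(x_1,x_2,J^i\phi)$. It is an irreducible surface of degree $O_i(1)$, in a space of dimension $O_i(1)$. Over $X^\circ$ it coincides with that image. So near the point above $p$, it is the graph of $J^i\phi_{p,X}$.

We construct $I_0\supset I_1\supset\cdots$ so that, for each $p$, the jet $J^i\phi_{p,X}(\bar p)$ is the same for all $(p,X)\in I_i$. This holds for $i=0$. Given $I_i$, each point $p$ occurring in it has a single lift $p^{(i)}=(\bar p,J^i\phi_{p,X}(\bar p))$, and different points have different lifts. The pairs $(p^{(i)},X^{(i)})$ with $(p,X)\in I_i$ have $k$ degrees of freedom and multiplicity $C_0$. Apply Proposition \ref{prop:count} to them, and let $I_{i+1}\subset I_i$ correspond to $I^*$. Then $|I_i\setminus I_{i+1}|$ is bounded by \eqref{eq:PS}, with a constant that also depends on $i$.

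Let $(p,X)$ and $(p,X')$ be different elements of $I_{i+1}$, and put $G=J^i\phi_{p,X}-J^i\phi_{p,X'}$. The point $\bar p$ is an isolated real zero of $G$, because it is one of $\phi_{p,X}-\phi_{p,X'}$. It is not an isolated complex zero, by the choice of $I_{i+1}$. Lemma \ref{lem:plane} gives $dG(\bar p)=0$. So the jets of order $i+1$ agree, as required.

We stop at $i=\delta^2$. Suppose that $(p,X)$ and $(p,X')$ are different elements of $I_{\delta^2}$. Choose a polynomial $F$ of degree at most $\delta$ that vanishes on $X'$ but not on $X$. Since the jets agree, $F|_X$ vanishes at $p$ to order greater than $\delta^2$. This contradicts the remark after Proposition \ref{prop:bezout}. Hence $|I_{\delta^2}|\le m$, and summing over the $O(1)$ steps proves the theorem.
\end{proof}

\section{Sharpness of the exponents}

We prove Theorem \ref{thm:sharp} using graphs of polynomial maps over an integer grid. Most coordinates of the maps are affine with small coefficients, which keeps the number of points small. A few random nonlinear coordinates make the intersections finite and supply the $k$ degrees of freedom. Random thinning of lattice examples is a familiar device (see for instance \cite{Sheffer}), and the linear parts come from Delsarte's rank-metric codes \cite{Del}.

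\subsection{The construction}
Choose $a>0$ with $\beta=(1+ak)/(2+a)$, and put $\nu=1+ak$. Let $0<\eta<1$ be small. Choose positive integers $j,K,d$, in this order, so that
\[
\nu/j\le\eta/4,\qquad K\ge k,\qquad aK/j>2\nu,\qquad jK/d\le\eta/4.
\]
In this section implicit constants may depend on these parameters, and $M$ tends to infinity. Put
\[
n=\lfloor M^{\nu-\eta}\rfloor,\qquad H=\lceil M^{1/d}\rceil,\qquad R=\lceil M^{a/j}\rceil,
\]
and choose a prime $q$ between $M^{\nu/(dj)}$ and $2M^{\nu/(dj)}$.

The maps $z\mapsto\sum_{l=0}^{j-1}c_lz^{q^l}$, with $c_l\in\FF_{q^d}$, are $\FF_q$-linear maps of $\FF_{q^d}$. There are $q^{dj}\ge n$ of them, and the difference of two has at most $q^{j-1}$ zeros. Represent $n$ of them by $d\times d$ integer matrices $A_1,\dots,A_n$ with entries in $[0,q)$. Reducing modulo $q$ cannot increase the rank, so for $i\ne i'$ the complex kernel of $A_i-A_{i'}$ has dimension less than $j$.

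For each $i$ choose $b_i\in\{1,\dots,H\}^d$, and polynomials $F_{i,1},\dots,F_{i,j}$ of degree at most $K$ in $d$ variables with all coefficients in $\{1,\dots,R\}$. Make all these choices uniformly and independently. Define
\[
S_i=\big\{\big(x,\ A_ix+b_i,\ F_{i,1}(x),\dots,F_{i,j}(x)\big):x\in\CC^d\big\}\subset\CC^{2d+j}.
\]
This is a smooth irreducible variety, defined over $\RR$, of degree at most $K^j$.

Evaluations at $s\le K+1$ distinct points are independent linear conditions on polynomials of degree at most $K$. They determine some $s$ of the coefficients from the others. Therefore
\begin{equation}\label{eq:prob}
\Pr\big[F_{i,l}\text{ takes prescribed values at $s$ given points}\big]\le R^{-s}.
\end{equation}

\subsection{Intersections}
Fix $i\ne i'$, and condition on $b_i$ and on $S_{i'}$. The solutions of $A_ix+b_i=A_{i'}x+b_{i'}$ form an affine subspace of dimension less than $j$, possibly empty. Impose the equations $F_{i,l}=F_{i',l}$ one at a time. By B\'ezout's theorem there are at most $K^j$ irreducible components at each stage. A component of positive dimension contains $K$ distinct points, so by \eqref{eq:prob} the next equation holds identically on it with probability at most $R^{-K}$. Thus, with probability $1-O(R^{-K})$, every equation cuts every such component properly, and then $|S_i\cap S_{i'}|\le K^j$. Since $n^2R^{-K}\le M^{2\nu-aK/j}\to0$, this bound holds for all pairs with probability tending to $1$.

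Next, $S_i$ contains $k$ given distinct points with probability at most $H^{-d}R^{-jk}\le M^{-\nu}$. Indeed, this is impossible unless their $x$-coordinates are distinct, and in that case $b_i$ is determined and \eqref{eq:prob} applies to each $F_{i,l}$.

Fix an integer $C>2\nu/\eta$ and a list of $C+2$ distinct indices. Condition on the first two varieties, and suppose that they share at most $K^j$ points. The probability that the other $C$ varieties all contain some one $k$-element subset of these points is $O(M^{-\nu C})$. Summing over all lists gives $O(n^{C+2}M^{-\nu C})=O(M^{2\nu-\eta C})$, which tends to $0$. So for large $M$ some choice satisfies the first assertion of Theorem \ref{thm:sharp}, with $C_0=\max(K^j,C+1)$.

\subsection{Incidences}
The points of the varieties $S_i$ with $x\in\{1,\dots,H\}^d$ are integer points, and they lie in a box containing
\[
H^d\cdot O(qH)^d\cdot O(RH^K)^j=O\big(M^{2+a+\nu/j+jK/d}\big)=O\big(M^{2+a+\eta/2}\big)
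\]
integer points. For large $M$, include them in a set of exactly $m=\lceil M^{2+a+\eta}\rceil$ real points. There are at least $nH^d\ge nM\geq\frac12M^{\nu+1-\eta}$ incidences. On the other hand,
\[
k(2+a)+(2k-2)\nu=(2k-1)(\nu+1)
\]
and $k\le2k-2$, so $m^{\frac k{2k-1}}n^{\frac{2k-2}{2k-1}}=O(M^{\nu+1})$. Finally, $\log n/\log m$ tends to $(\nu-\eta)/(2+a+\eta)$, which tends to $\beta$ as $\eta\to0$. Taking $\eta$ sufficiently small proves Theorem \ref{thm:sharp}.\qed

\section{Open problems and future work}\label{sec:open}

\subsection{Real intersections in higher dimensions}
We do not know whether Theorem \ref{thm:surf} holds for real algebraic sets of every dimension. Proposition \ref{prop:count} reduces the question to incidences at which the complex varieties meet pairwise in positive dimension. For surfaces, Lemma \ref{lem:plane} then forces a common tangent plane. In dimension three the lemma is false, as the map $(x_1,x_2,x_3)\mapsto(x_1,x_2^2+x_3^2)$ shows.

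\subsection{Fixed dimension}
The dimension in Theorem \ref{thm:sharp} grows as $\epsilon\to0$, and we do not claim that the examples are transverse. Better exponents may therefore hold for $k\ge3$ in a fixed dimension, or under transversality. For algebraic curves in $\RR^2$, Sharir and Zahl \cite{SZ} improve on \eqref{eq:PS} when the curves come from a $k$-dimensional family with $k\geq 3$. Even for plane curves the true exponent is unknown; see \cite{SukZhou}. It would be interesting to have a power saving for surfaces in $\RR^4$.

\subsection{Positive characteristic}
Lemma \ref{lem:forster} relies on positivity, and Lemma \ref{lem:local} uses characteristic zero. In view of \cite{Lew,MX,Yu}, it is natural to ask whether Corollary \ref{cor:flats} holds over all fields, with a correction term that depends on the characteristic.

\begin{thebibliography}{99}

\bibitem{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson, A.~Yehudayoff. Fractional Sylvester--Gallai theorems. \emph{Proc. Natl. Acad. Sci. USA} 110:19213--19219. 2013.

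\bibitem{Barthe} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.} 134:335--361. 1998.

\bibitem{Del} P.~Delsarte. Bilinear forms over a finite field, with applications to coding theory. \emph{J. Combin. Theory Ser. A} 25:226--241. 1978.

\bibitem{Dem} J.-P.~Demailly. A numerical criterion for very ample line bundles. \emph{J. Differential Geom.} 37:323--374. 1993.

\bibitem{DSW1} Z.~Dvir, S.~Saraf, A.~Wigderson. Improved rank bounds for design matrices and a new proof of Kelly's theorem. \emph{Forum Math. Sigma} 2:e4. 2014.

\bibitem{DSW2} Z.~Dvir, S.~Saraf, A.~Wigderson. Superquadratic lower bound for 3-query locally correctable codes over the reals. \emph{Theory Comput.} 13, Paper 11. 2017.

\bibitem{ESZ} J.~Ellenberg, J.~Solymosi, J.~Zahl. New bounds on curve tangencies and orthogonalities. \emph{Discrete Anal.}, Paper 18. 2016.

\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65:612--625. 2002.

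\bibitem{Fulton} W.~Fulton. \emph{Intersection theory}, second edition. Springer, Berlin. 1998.

\bibitem{GK} L.~Guth, N.~Katz. On the Erd\H{o}s distinct distances problem in the plane. \emph{Ann. of Math.} 181:155--190. 2015.

\bibitem{QH} Le Quang-Ham. A planar algebraic Zarankiewicz theorem over prime fields. arXiv:2609.33327. 2026.

\bibitem{Lew} M.~Lewko. A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023. 2026.

\bibitem{MX} C.~Miao, R.~Xie. The Szemer\'edi--Trotter estimate in finite field with its applications. arXiv:2609.35190. 2026.

\bibitem{PS} J.~Pach, M.~Sharir. On the number of incidences between points and curves. \emph{Combin. Probab. Comput.} 7:121--127. 1998.

\bibitem{SW} S.~Sather-Wagstaff. Intersections of symbolic powers of prime ideals. \emph{J. London Math. Soc.} 65:560--574. 2002.

\bibitem{SZ} M.~Sharir, J.~Zahl. Cutting algebraic curves into pseudo-segments and applications. \emph{J. Combin. Theory Ser. A} 150:1--35. 2017.

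\bibitem{Sheffer} A.~Sheffer. Lower bounds for incidences with hypersurfaces. \emph{Discrete Anal.}, Paper 16. 2016.

\bibitem{SSZ} A.~Sheffer, E.~Szab\'o, J.~Zahl. Point-curve incidences in the complex plane. \emph{Combinatorica} 38:487--499. 2018.

\bibitem{SoT} J.~Solymosi, T.~Tao. An incidence theorem in higher dimensions. \emph{Discrete Comput. Geom.} 48:255--280. 2012.

\bibitem{SukZhou} A.~Suk, S.~Zhou. Extremal structure in dense arrangements of $k$-intersecting curves. arXiv:2605.20705. 2026.

\bibitem{SzT} E.~Szemer\'edi, W.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3:381--392. 1983.

\bibitem{TY} J.~Tidor, H.-H.~H.~Yu. Multilevel polynomial partitioning and semialgebraic hypergraphs: regularity, Tur\'an, and Zarankiewicz results. arXiv:2407.20221. 2024.

\bibitem{TYZak} J.~Tidor, H.-H.~H.~Yu, D.~Zakharov. The Erd\H{o}s distinct distances problem in $\RR^3$. arXiv:2608.14454. 2026.

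\bibitem{TYZ} J.~Tidor, H.-H.~H.~Yu, Y.~Zhao. Joints of varieties. \emph{Geom. Funct. Anal.} 32:302--339. 2022.

\bibitem{Toth} C.~T\'oth. The Szemer\'edi--Trotter theorem in the complex plane. \emph{Combinatorica} 35:95--126. 2015.

\bibitem{TothV1} C.~T\'oth. The Szemer\'edi--Trotter theorem in the complex plane, first version. arXiv:math/0305283v1. 2003.

\bibitem{Wal20} M.~Walsh. The polynomial method over varieties. \emph{Invent. Math.} 222:469--512. 2020.

\bibitem{Wal23} M.~Walsh. Concentration estimates for algebraic intersections. \emph{Amer. J. Math.} 145:435--475. 2023.

\bibitem{Yu} H.-H.~H.~Yu. Two proofs and a tight Szemer\'edi--Trotter theorem. arXiv:2610.10649. 2026.

\bibitem{YZ} H.-H.~H.~Yu, Y.~Zhao. Joints tightened. \emph{Amer. J. Math.} 145:569--583. 2023.

\bibitem{Zahl} J.~Zahl. A Szemer\'edi--Trotter type theorem in $\RR^4$. \emph{Discrete Comput. Geom.} 54:513--572. 2015.

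\end{thebibliography}

\end{document}
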